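\documentclass[oneside,a4paper,leqno,11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\cd}{\check\delta}

\begin{document}
\title[Small eigenvalues and a Poincar\'e inequality]{Small Hodge eigenvalues and a Poincar\'e inequality under a lower sectional curvature bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We decide whether Gromov's Betti number theorem has a spectral version, i.e., whether closed forms on an $n$-manifold with $\sec\ge-1$ and $\diam\le D$ satisfy a uniform Poincar\'e inequality outside a space of bounded dimension. The answer depends on the norm.

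(1) In $L^2$ it is negative. The sphere $S^8$ carries metrics with $\sec\ge1$ whose Hodge Laplacian has arbitrarily many arbitrarily small eigenvalues. Examples with $\sec\ge0$ and bounded diameter exist in every dimension $n\ge8$ and every degree $2\le p\le n-2$.

(2) In the supremum norm it is positive, in all dimensions and degrees, with no assumption on the volume. The proof uses the gradient retraction by the distance to a sphere, which appears in the work of Rong--Xu and Xu--Yao on collapsed Alexandrov spaces.
\end{abstract}
\maketitle

\section{Introduction}

This paper shows that Gromov's bound for the Betti numbers does not extend to the small eigenvalues of the Hodge Laplacian, and proves the version of that extension which does hold. Write $\lambda^p_k(M,g)$ for the $k$-th positive eigenvalue, counted with multiplicity, of $dd^*+d^*d$ on $p$-forms of a closed Riemannian manifold. All manifolds are connected, and $B_r(x)$ is the open ball of radius $r$ about $x$.

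\begin{theorem}[Many small eigenvalues]\label{thm-eigen}
Let $N\ge1$ and $\eta>0$.
\begin{enumerate}
\item There is a metric $g$ on $S^8$ with $\sec\ge1$ and $\lambda_N^p(S^8,g)<\eta$ for $p=3,4,5$.
\item There is a metric $\hat g$ on $S^8$ with $\sec>0$, $\diam\le\pi$ and $\lambda_N^p(S^8,\hat g)<\eta$ for $p=2,6$.
\item For every $n\ge8$ and $2\le p\le n-2$, the manifold $S^8\times T^{n-8}$ has a metric with $\sec\ge0$, $\diam\le2\pi$ and $\lambda_N^p<\eta$.
\end{enumerate}
\end{theorem}

Gromov \cite{Gr81} proved that the total Betti number of a closed $n$-manifold with $\sec\ge-1$ and $\diam\le D$ is at most $C(n,D)$. By Hodge theory this bounds the multiplicity of the eigenvalue zero. The Betti number bounds that come from Bochner's formula and the heat kernel give more: they count all eigenvalues below a fixed level (see the survey \cite{Be88}). This leads to the following question.

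\begin{question}\label{q-main}
Are there $N(n,D)$ and $c(n,D)>0$ such that the Hodge Laplacian of every closed $n$-manifold with $\sec\ge-1$ and $\diam\le D$ has at most $N(n,D)$ eigenvalues below $c(n,D)$?
\end{question}

The Bochner method answers it affirmatively in degrees $0$, $1$, $n-1$ and $n$, where a lower Ricci bound suffices. It does so in all degrees when the curvature operator is bounded below, and in particular when $|\sec|\le1$. Some positive eigenvalues may still tend to zero in a collapse. This was found by Colbois--Courtois \cite{CC90}, and Lott \cite{Lo02} analyzed it under two-sided curvature bounds.

Under a lower bound alone, Takahashi \cite{Ta02} found small eigenvalues on collapsing spheres, and Lott \cite{Lo04} bounded their number from below for a class of collapses. Ann\'e--Takahashi \cite{AT} obtained any number of small eigenvalues on nonnegatively curved spheres, with the volume normalized in place of the diameter. To our knowledge Question \ref{q-main} has remained open. Theorem \ref{thm-eigen} answers it negatively, even for positive curvature.

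\begin{remark}
By the Bochner bounds just recalled, the range of degrees in Theorem \ref{thm-eigen}(3) is optimal. We do not settle Question \ref{q-main} in dimensions $4\le n\le7$.
\end{remark}

Question \ref{q-main} can be put without eigenvalues. It asks whether all closed forms in a subspace of bounded codimension have primitives $\alpha$ with $\|\alpha\|_{L^2}\le C\|d\alpha\|_{L^2}$. In the supremum norm this is true.

\begin{theorem}[Poincar\'e inequality]\label{thm-poincare}
There are $N=N(n,D)$ and $C=C(n,D)$ with the following property. Let $M$ be a closed $n$-manifold with $\sec\ge-1$ and $\diam M\le D$, and let $1\le p\le n$. Then the space of smooth closed $p$-forms has a subspace $V$ of codimension at most $N$, and there is a linear map $K:V\to\Omega^{p-1}(M)$, such that
$$dK\omega=\omega,\qquad \|K\omega\|_\infty\le C\cdot\diam M\cdot\|\omega\|_\infty\qquad(\omega\in V).$$
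\end{theorem}

Forgetting the estimate, one recovers Gromov's theorem with real coefficients. For $\sec\ge0$ the constants depend only on $n$, by scaling. In the appendix we show that the supremum norm cannot be replaced by any $L^q$ norm with $2\le q<\infty$.

Here are the ideas of the proofs. Xu--Yao \cite[Section 2]{XY19}, following Rong--Xu \cite{RX12}, retract a neighborhood of a collapsed fiber by gradient flows of the distance to a surrounding sphere. The Lipschitz bound for gradient flows also drives the gradient push of Kapovitch--Petrunin--Tuschmann \cite{KPT10} and \cite{XY19}; see especially the Key Lemma in \cite[Section 3]{KPT10}. A flow of this kind has bounded time and bounded Lipschitz constant, however much it shrinks a ball, so it acts boundedly on forms in the supremum norm. We prove Theorem \ref{thm-poincare} by running Gromov's induction \cite{Gr81} with this flow in place of his isotopies.

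The same flow shows where to look for Theorem \ref{thm-eigen}. Consider a thin neck whose cross-section is the Hopf bundle $S^3\to S^7\to S^4$, with fiber of size $a(r)$ and base of size $b(r)$. The flow carries outer sections to inner ones almost without expansion, so $a$ and $b$ are essentially monotone. Hence the pointwise norm $a^{-3}$ of the fiber volume form is monotone too. Its $L^2$ density, however, is $b^4/a^3$, and a quotient of monotone functions may oscillate at as many scales as one wishes. Each deep oscillation will give a small eigenvalue.

Curvature permits this because two quantities separate. The curvature of mixed planes has order $a^2/b^4$, while the fiber form fails to be closed only by a relative amount $a^3/b^4$. When $a\sim\epsilon^3$ and $b\sim\epsilon^2$, the first tends to infinity and the second to zero. The verification of Theorem \ref{thm-eigen} is a direct computation, logically independent of Theorem \ref{thm-poincare}.

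Section 2 contains the proof of Theorem \ref{thm-poincare}. Section 3 reduces Theorem \ref{thm-eigen} to three claims, which are established in Sections 4 and 5. The appendix treats other exponents.

\section{Poincar\'e inequality in the supremum norm}

\subsection{Proof of Theorem \ref{thm-poincare}}

We may assume $D\ge2$. The statement is scale invariant, so we enlarge the metric until $\diam M=D$; the bound $\sec\ge-1$ persists. Every point of $M$ then has a point at distance $1$ from it. In this section $\|\cdot\|$ is the supremum norm over the domain of a form, and $|xy|$ denotes distance.

\begin{definition}\label{def-good}
A pair $(x,r)$ is \emph{$(N,C)$-good} if the following holds for each $0\le p\le n$. The space of bounded smooth closed $p$-forms on $B_{10r}(x)$ has a subspace $V$ of codimension at most $N$, and there is a linear map $K:V\to\Omega^{p-1}(B_r(x))$ with
$$dK\omega=\omega\ \text{ on }B_r(x),\qquad \|K\omega\|\le Cr\|\omega\|.$$
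For $p=0$ this means that $V=\{0\}$.
\end{definition}

\begin{theorem}\label{thm-local}
There are $N,C$, depending only on $n$ and $D$, such that every pair $(x,r)$ with $0<r\le10^{-3}$ is $(N,C)$-good.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm-poincare}]
By Theorem \ref{thm-local}, Lemma \ref{lem-glue} below applies with $r=2D$ and $\tau=1/(2000D)$. Since $B_{2D}(x)=M$, its conclusion is the theorem.
\end{proof}

\subsection{A sufficient condition for a good pair}

The next lemma is the \v Cech--de Rham argument \cite[Section 8]{BT82} with estimates, applied to nested covers as in \cite{Gr81}. Compare \cite{Mc93} for a version in $L^2$.

\begin{lemma}\label{lem-glue}
Let $0<r\le2D$ and $0<\tau\le1/10$. Suppose that $(z,\rho)$ is $(N,C)$-good for all $z\in B_r(x)$ and $0<\rho\le\tau r$. Then $(x,r)$ is $(N',C')$-good, where $N'$ and $C'$ depend only on $n,D,\tau,N,C$.
\end{lemma}

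\begin{proof}
Let $c$ denote constants depending only on $n,D,\tau,N,C$. Put $\rho_t=12^{-t}\tau r$ for $0\le t\le n$. Choose a maximal $\rho_n/4$-separated set $\{x_i\}$ in $B_r(x)$. By volume comparison it has at most $c$ elements. Let $U_i=B_{\rho_n}(x_i)$. Choose smooth functions $\varphi_i\ge0$ supported in $U_i$, with $\sum\varphi_i=1$ on $B_r(x)$ and $|d\varphi_i|\le c/r$.

A \emph{$t$-simplex} is an ordered tuple $I=(i_0,\dots,i_t)$ with $U_{i_0}\cap\dots\cap U_{i_t}\ne\emptyset$. Write $\cd$ for the \v Cech coboundary. For $1\le t\le n$ we have
\begin{equation}\label{eq-nested}
B_{10\rho_t}(x_{i_0})\subset B_{\rho_{t-1}}(x_{i_l})\qquad(0\le l\le t).
\end{equation}

Let $\omega$ be a bounded closed $p$-form on $B_{10r}(x)$. For $t=0,\dots,p$ we construct $(p-t-1)$-forms $\alpha^t_I$ on $B_{\rho_t}(x_{i_0})$, indexed by the $t$-simplices and linear in $\omega$, such that
$$d\alpha^0=\omega,\qquad d\alpha^t=\cd\alpha^{t-1}\ \ (t\ge1),\qquad \|\alpha^t_I\|\le cr^{t+1}\|\omega\|.$$
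At stage $t$, the prescribed value of $d\alpha_I^t$ is a bounded form on $B_{10\rho_t}(x_{i_0})$, by \eqref{eq-nested}. It is closed because $d\omega=0$, $\cd\omega=0$ and $\cd\cd=0$. We require it to lie in the subspace $V$ of the good pair $(x_{i_0},\rho_t)$, and we apply the corresponding map $K$. Each simplex imposes at most $N$ linear conditions on $\omega$. So the construction works on a subspace of codimension at most $c$.

For $p=0$ the conditions force the constant $\omega$ to vanish. For $p\ge1$ the last stage says that $\cd\alpha^{p-1}=0$. Restrict all cochains to the cover $\{U_i\cap B_r(x)\}$ of $B_r(x)$ and set
$$(k\gamma)_{i_0\dots i_{t-1}}=\sum_i\varphi_i\,\gamma_{i\,i_0\dots i_{t-1}}.$$
Then $\cd k+k\cd$ is the identity on cochains of positive degree. Define
$$\gamma^{p-1}=\alpha^{p-1},\qquad \gamma^{t-1}=\alpha^{t-1}-d(k\gamma^t)\quad(t=p-1,\dots,1).$$
Clearly $d\gamma^t=d\alpha^t$. If $\cd\gamma^t=0$, then $\gamma^t=\cd k\gamma^t$, and therefore $\cd\gamma^{t-1}=d\alpha^t-d\gamma^t=0$. So $\gamma^0$ is a form on $B_r(x)$, and $d\gamma^0=\omega$. Finally,
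$$\|\gamma^{t-1}\|\le\|\alpha^{t-1}\|+\frac cr\|\gamma^t\|+c\|\cd\alpha^{t-1}\|.$$
By downward induction $\|\gamma^t\|\le cr^{t+1}\|\omega\|$. Take $K\omega=\gamma^0$.
\end{proof}

\subsection{Gradient retraction of a ball}

For $y\in M$ and $0<t\le1$, let $\Sigma_y(t)$ be the set of initial directions of minimal geodesics of length $t$ starting at $y$. It is compact and nonempty, and it grows as $t$ decreases. Let $\nu(y,t)$ be the largest number of directions in $\Sigma_y(t)$ with pairwise angles at least $1/10$. Then $\nu(y,t)\le\nu_0(n)$, and $\nu(y,t)$ is nonincreasing in $t$.

For $0<R\le1$, let $s_R(y)\in[0,R]$ be the infimum of those $t\in(0,R]$ for which every direction in $\Sigma_y(t)$ is within angle $1/10$ of $\Sigma_y(R)$. Below this scale a new direction appears:
\begin{equation}\label{eq-rank}
\nu(y,t)\ge\nu(y,R)+1\qquad\text{for }0<t<s_R(y).
\end{equation}
Above this scale we can retract.

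\begin{proposition}\label{prop-retract}
Let $0<R\le1$, $r=R/1000$ and $s_R(y)<s\le r$. There is a smooth vector field $X$ on $B_{5r}(y)$ with $|X|\le2$ whose flow $\Phi_t$ maps $B_{5r}(y)$ into itself for $t\ge0$, and satisfies
$$|d\Phi_t|\le2\quad(0\le t\le10r),\qquad \Phi_{10r}(B_{5r}(y))\subset B_{2s}(y).$$
\end{proposition}

\begin{proof}
Let $Z=M\setminus B_R(y)$ and $f=\dist_Z$, so that $f(y)=R$. Points of $B_{6r}(y)$ are at distance more than $R/2$ from $Z$, and $\coth(R/2)\le3/R$. By Hessian comparison, the functions $\dist_z$ with $z\in Z$ are $(3/R)$-concave on $B_{6r}(y)$. So is their infimum $f$.

Let $w$ be a point with $t=|yw|\in[s,5r]$. A minimal geodesic $[yw]$ makes an angle at most $1/10$ with some minimal geodesic $[yz]$ of length $R$. The first variation formula and semiconcavity give
\begin{equation}\label{eq-drop}
f(w)\le|zw|\le R-t\cos\tfrac1{10}+\frac{3t^2}{2R}\le f(y)-0.98\,t.
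\end{equation}

We use the smoothing theorem of Greene--Wu \cite{GW79}. It approximates a $1$-Lipschitz $\lambda$-concave function, uniformly on a compact subset of its domain, by smooth functions whose gradient and Hessian are bounded above by numbers arbitrarily close to $1$ and $\lambda$. Thus there is a smooth $\tilde f$ near the closure of $B_{5r}(y)$ with
$$|\tilde f-f|\le s/100,\qquad|\nabla\tilde f|\le2,\qquad\Hess\tilde f\le4/R.$$
Put $X=\nabla\tilde f$. Let $\zeta$ be the direction at $w$ of any minimal geodesic to $y$. By \eqref{eq-drop},
$$0.96\,t\le\tilde f(y)-\tilde f(w)\le t\langle X,\zeta\rangle+\frac{2t^2}{R},$$
so $\langle X,\zeta\rangle\ge1/2$. Hence $\dist_y$ decreases at rate at least $1/2$ along the flow while it lies in $[s,5r]$. This proves both inclusions. The Hessian bound gives $|d\Phi_t|\le e^{4t/R}\le2$ for $0\le t\le10r$.
\end{proof}

The ratio $s/r$ may be arbitrarily small, and the bounds do not depend on it.

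\subsection{Induction on the rank}

For $0<r\le10^{-3}$, define the \emph{rank} of $(x,r)$ to be the minimum of $\nu(y,1000r)$ over $y\in B_{10r}(x)$.

\begin{proof}[Proof of Theorem \ref{thm-local}]
We show by downward induction on $j$ that all pairs of rank at least $j$ are $(N_j,C_j)$-good, with constants depending only on $n,D,j$. For $j>\nu_0(n)$ there are no such pairs. Assume the statement for $j+1$, and let $(x,r)$ have rank at least $j$. Put $R=1000r$ and $s(\cdot)=s_R(\cdot)$.

Step 1. \emph{Suppose that $0<r'\le r$, that $B_{3r'}(y)\subset B_{10r}(x)$, and that $s(z)\ge r'/100$ for all $z\in B_{3r'}(y)$. Then $(y,r')$ is $(N',C')$-good, with $N',C'$ depending only on $n,D,j$.}

Indeed, \eqref{eq-rank} gives $\nu(z,r'/200)\ge j+1$ on $B_{3r'}(y)$. So every pair $(z,\rho)$ with $z\in B_{r'}(y)$ and $\rho\le r'/200000$ has rank at least $j+1$. The induction hypothesis and Lemma \ref{lem-glue} prove the assertion.

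Step 2. If $s\ge r/100$ on $B_{3r}(x)$, then Step 1 applies to $(x,r)$ and we are done. Otherwise pick $y_0\in B_{3r}(x)$ with $s(y_0)<r/100$. Choose $0<\iota<r/100$ so small that all exponential maps of $M$ are $2$-bi-Lipschitz diffeomorphisms on balls of radius $4\iota$.

Given $y_i$, stop if $s(y_i)<\iota$, or if $s\ge s(y_i)/2$ on $B_{12s(y_i)}(y_i)$. If neither holds, choose $y_{i+1}$ in that ball with $s(y_{i+1})<s(y_i)/2$. The process stops after finitely many steps, at a point $y$ with $|yy_0|\le24s(y_0)<r/4$. Put
$$r'=4\max\{s(y),\iota\}<r/25.$$
Then
$$B_r(x)\subset B_{5r}(y)\subset B_{10r}(x),\qquad B_{10r'}(y)\subset B_{10r}(x).$$
If $s(y)<\iota$, the usual Poincar\'e lemma shows that $(y,r')$ is $(1,c(n))$-good. In the other case Step 1 applies to $(y,r')$. After enlarging $N'$ and $C'$, the pair $(y,r')$ is $(N',C')$-good in both cases. Let $V'$ and $K'$ be its subspace and map.

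Step 3. Apply Proposition \ref{prop-retract} at $y$ with $r'/2$ in the role of $s$. Let $\omega$ be a bounded closed form on $B_{10r}(x)$ whose restriction to $B_{10r'}(y)$ lies in $V'$. Such forms make up a subspace of codimension at most $N'$. On $B_r(x)$ define
$$K\omega=\Phi_{10r}^*\bigl(K'\omega\bigr)-\int_0^{10r}\Phi_t^*(i_X\omega)\,dt.$$
Cartan's formula gives $dK\omega=\omega$. The bounds on $X$ and $d\Phi_t$ give $\|K\omega\|\le c(n)(C'+1)r\|\omega\|$. This completes the induction.
\end{proof}

\section{Small eigenvalues on the eight-sphere}

\subsection{Proof of Theorem \ref{thm-eigen}}

Regard $S^7$ as the unit sphere in $\mathbb H^2$. The group $\Sp(2)$ acts on the left and $\Sp(1)=S^3$ acts on the right. Let $\xi_1,\xi_2,\xi_3$ be the unit Killing fields of the right action, and let $\sigma_1,\sigma_2,\sigma_3$ be the dual $1$-forms. The round metric is $g_0=g_H+\sigma_1^2+\sigma_2^2+\sigma_3^2$, where $g_H$ is its horizontal part. We view $S^8$ as the suspension of $S^7$ and consider metrics
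\begin{equation}\label{eq-metric}
g=dr^2+b(r)^2g_H+a(r)^2(\sigma_1^2+\sigma_2^2+\sigma_3^2).
\end{equation}
They are invariant under $G=\Sp(2)\times\Sp(1)$. The Rayleigh quotient of a form $\alpha$ is
$$\mathcal R(\alpha)=\frac{\|d\alpha\|_{L^2}^2+\|d^*\alpha\|_{L^2}^2}{\|\alpha\|_{L^2}^2}.$$

Fix $N\ge1$ and $0<\delta\le1/4$. In Section \ref{sec-profile} we define smooth functions $B,P$ on $[0,1]$, a compact interval $J\subset(0,1)$, and nonzero smooth functions $u_1,\dots,u_N$ with disjoint supports in the interior of $J$. For $e=2,3$ put
$$Q_e(u)=\frac{\int_J(u')^2\,B^4P^{-e}\,dr}{\int_Ju^2\,B^4P^{-e}\,dr}.$$

\begin{claim}\label{claim-main}
These data have the following properties.
\begin{enumerate}
\item[(A)] For all small $\epsilon>0$ there is a smooth metric $g_\epsilon$ on $S^8$, of the form \eqref{eq-metric}, with $\sec\ge1$. It contains a region $J\times S^7$ on which
$$b=\epsilon^2B,\qquad a^{-2}=b^{-2}+(\epsilon^3P)^{-2}.$$
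\item[(B)] There are a $3$-form $\theta$ and a $2$-form $\beta$ on $S^7$, and smooth metrics $\hat g_\epsilon\le g_\epsilon$ on $S^8$ with $\sec>0$, such that for each $k$ the form $u_k\theta$ is $g_\epsilon$-coclosed and
$$\lim_{\epsilon\to0}\mathcal R_{g_\epsilon}(u_k\theta)=Q_3(u_k),\qquad\lim_{\epsilon\to0}\mathcal R_{\hat g_\epsilon}(u_k\beta)=Q_2(u_k).$$
\item[(C)] $Q_e(u_k)\le C(N)\delta$ for $e=2,3$ and all $k$.
\end{enumerate}
\end{claim}

\begin{proof}[Proof of Theorem \ref{thm-eigen}]
Choose $\delta$ with $C(N)\delta<\eta$, and then choose $\epsilon$ small. The forms $u_k\theta$ have disjoint supports. So they span an $N$-dimensional space of coclosed $3$-forms on which $\mathcal R_{g_\epsilon}<\eta$. By the min-max principle, there are $N$ independent coclosed eigenforms of degree $3$ with eigenvalues below $\eta$. These eigenvalues are positive because $H^3(S^8;\mathbb R)=0$. Applying $d$ and the Hodge star produces $N$ independent eigenforms in degrees $4$ and $5$, with the same eigenvalues. This proves (1).

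In the same way, the forms $u_k\beta$ and the Hodge star give the eigenvalue bounds in (2). By Myers' theorem, $\diam\hat g_\epsilon\le\diam g_\epsilon\le\pi$.

For (3), write $p=p_0+j$ with $2\le p_0\le6$ and $0\le j\le n-8$. Take the product of the example in degree $p_0$ with a flat torus of diameter at most $\pi$. Wedge its eigenforms with a nonzero parallel $j$-form on the torus.
\end{proof}

\subsection{The profile functions}\label{sec-profile}

The functions $B$ and $P$ will take turns in growing linearly. Define scales
$$t_k=\delta^{8^k}\quad(0\le k\le N),\qquad r_k=t_{k-1}^4\quad(1\le k\le N).$$
Thus $t_k=r_k^2$, and $2t_k\le r_k\le t_{k-1}/4$. Let $I_k=[t_k,t_{k-1}]$ and $J=[t_N,t_0]$. Define coefficients by
$$\alpha_1=\gamma_1=1,\qquad\alpha_{k+1}=\alpha_k\frac{t_k}{r_k},\qquad\gamma_{k+1}=\gamma_k\frac{r_k}{t_{k-1}}.$$
With $\psi(x)=x/(1+x)$, put
$$B_0(r)=\sum_{k=1}^N\alpha_k\,\psi\Bigl(\frac r{r_k}\Bigr),\qquad P_0(r)=\gamma_{N+1}+\sum_{k=1}^N\gamma_k\,\psi\Bigl(\frac r{t_{k-1}}\Bigr),$$
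and
$$B(r)=B_0(r)\cos\frac{\pi r}2,\qquad P(r)=P_0(r)\cos\frac{3r}2.$$
The functions $B_0$ and $P_0$ are nonnegative, increasing and concave. Differentiating twice gives
\begin{equation}\label{eq-concave}
B''\le-2B,\qquad P''\le-2P\qquad\text{on }[0,1].
\end{equation}
Moreover $P>0$ on $[0,1]$, $B>0$ on $(0,1)$, $B(0)=B(1)=0$, and $B'(0)>0>B'(1)$.

Finally, choose smooth functions $0\le u_k\le1$, supported in the interior of $I_k$ and equal to $1$ on $[2t_k,t_{k-1}/2]$. We require $|u_k'|\le2/t_k$ on $[t_k,2t_k]$ and $|u_k'|\le4/t_{k-1}$ on $[t_{k-1}/2,t_{k-1}]$.

\section{Proofs of Claims (B) and (C)}

In this section we take the metrics $g_\epsilon$ of (A) as given. As $\epsilon\to0$,
\begin{equation}\label{eq-asym}
b=\epsilon^2B,\qquad a=\epsilon^3P\,(1+O(\epsilon^2))\qquad\text{uniformly on }J.
\end{equation}
We write $u$ for any one of the $u_k$.

\begin{proof}[Proof of (B) for $3$-forms]
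The forms $\sigma_i$ are the components of an $\Sp(2)$-invariant connection $A$ on the Hopf bundle. Let $F$ be its curvature, which is horizontal. The Chern--Simons form
$$\langle A\wedge F\rangle-\tfrac16\langle A\wedge[A\wedge A]\rangle$$
is $G$-invariant, and its differential $\langle F\wedge F\rangle$ is horizontal. Multiplying by a constant, we obtain a $G$-invariant form
$$\theta=\sigma_1\wedge\sigma_2\wedge\sigma_3+\theta',$$
where $\theta'$ has one vertical and two horizontal factors, and $d\theta$ is horizontal. By homogeneity there are constants $c_1,c_2\ge0$ such that, for the metric \eqref{eq-metric},
\begin{equation}\label{eq-norms}
|\theta|^2=a^{-6}+c_1a^{-2}b^{-4},\qquad|d\theta|^2=c_2b^{-8}.
\end{equation}

The isotropy group of $G$ at a point of $S^7$ is $\Sp(1)\times\Sp(1)$. It acts on the tangent space $\operatorname{Im}\mathbb H\oplus\mathbb H$ by
$$(q_1,q_2)(v,h)=(q_2vq_2^{-1},\,q_1hq_2^{-1}).$$
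This representation has no nonzero invariant vector and no nonzero invariant $2$-form. Hence every $G$-invariant $2$-form on $S^8$ vanishes. In particular $d^*(u\theta)=0$.

The two terms of $d(u\theta)=u'\,dr\wedge\theta+u\,d\theta$ are orthogonal, and the volume density is $a^3b^4$. Therefore
\begin{equation}\label{eq-rayleigh}
\mathcal R_{g_\epsilon}(u\theta)=\frac{\int_J\bigl((u')^2+Wu^2\bigr)w\,dr}{\int_Ju^2w\,dr},
\end{equation}
where $w=|\theta|^2a^3b^4$ and $W=|d\theta|^2/|\theta|^2$. By \eqref{eq-asym} and \eqref{eq-norms}, uniformly on $J$,
$$W\le c_2\frac{a^6}{b^8}=O(\epsilon^2),\qquad\epsilon\,w\longrightarrow B^4P^{-3}.$$
So the quotient tends to $Q_3(u)$.
\end{proof}

\begin{proof}[Proof of (B) for $2$-forms]
Let $U(1)\subset\Sp(1)$ be the circle generated by $\xi_1$. Following Cheeger \cite{Ch73}, take the product of $(S^8,g_\epsilon)$ with a circle of radius $\epsilon^7$, and divide by the diagonal action of $U(1)$. The quotient is $S^8$ with the smooth metric
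$$\hat g_\epsilon=dr^2+b^2g_H+\ell^2\sigma_1^2+a^2(\sigma_2^2+\sigma_3^2),\qquad\ell^{-2}=a^{-2}+\epsilon^{-14}.$$
Clearly $\hat g_\epsilon\le g_\epsilon$. A plane orthogonal to the orbits projects injectively to the factor $S^8$, so it has positive curvature in the product. By O'Neill's formula, $\hat g_\epsilon$ has $\sec>0$.

Put $\beta=d\sigma_1$. The structure equation writes $\beta$ as $\pm2\sigma_2\wedge\sigma_3$ plus a horizontal form. So, for $\hat g_\epsilon$ and some constant $c_3\ge0$,
$$|\beta|^2=4a^{-4}+c_3b^{-4}.$$

The form $d^*(u\beta)$ is invariant under $\Sp(2)\times U(1)$. The isotropy group of this action fixes only the line through $\xi_1$ in a tangent space of $S^7$. Hence
$$d^*(u\beta)=f_0(r)\,dr+f_1(r)\,\sigma_1.$$
Pair this with test forms $v(r)\,dr$ and $v(r)\sigma_1$. The first are closed, so $f_0=0$. For the second, $d(v\sigma_1)=v'\,dr\wedge\sigma_1+v\beta$, and $dr\wedge\sigma_1$ is orthogonal to $\beta$. So $f_1=u\ell^2|\beta|^2$, and
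$$|d^*(u\beta)|^2=u^2\ell^2|\beta|^4,\qquad|d(u\beta)|^2=(u')^2|\beta|^2.$$
Thus $\mathcal R_{\hat g_\epsilon}(u\beta)$ equals the right side of \eqref{eq-rayleigh} with $w=|\beta|^2\ell a^2b^4$ and $W=\ell^2|\beta|^2$. Uniformly on $J$ we have $\ell/\epsilon^7\to1$, and so
$$W=O(\epsilon^2),\qquad\epsilon^{-9}w\longrightarrow4B^4P^{-2}.$$
The quotient tends to $Q_2(u)$.
\end{proof}

We write $X\asymp Y$ when $X/Y$ lies between two positive constants that depend only on $N$.

\begin{lemma}\label{lem-profile}
For $r\in I_k$,
$$B(r)\asymp\alpha_k\min\Bigl\{\frac r{r_k},1\Bigr\},\qquad P(r)\asymp\gamma_k\,\frac{\max\{r,r_k\}}{t_{k-1}}.$$
\end{lemma}

\begin{proof}
The cosine factors lie between $1/2$ and $1$ on $J$, and $\frac12\min\{x,1\}\le\psi(x)\le\min\{x,1\}$. From the recursions, the sequences $\alpha_j$ and $\gamma_j$ decrease, while the slopes $\alpha_j/r_j$ and $\gamma_j/t_{j-1}$ increase.

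The $k$-th term of $B_0$ has the asserted size. A term with $j>k$ is at most $\alpha_{k+1}=\alpha_kt_k/r_k$. A term with $j<k$ is at most $r\alpha_{k-1}/r_{k-1}=\alpha_kr/t_{k-1}$. On $I_k$ both bounds are at most $\alpha_k\min\{r/r_k,1\}$.

The $k$-th term of $P_0$ is comparable to $\gamma_kr/t_{k-1}$, and the terms with $j<k$ do not exceed this quantity. The terms with $j>k$ and the constant term are each at most $\gamma_{k+1}=\gamma_kr_k/t_{k-1}$. One of them is at least $\gamma_{k+1}/2$: the term $j=k+1$ if $k<N$, and the constant term if $k=N$.
\end{proof}

\begin{proof}[Proof of (C)]
Let $w=B^4P^{-e}$. By Lemma \ref{lem-profile},
$$w(r)\asymp w(r_k)\min\Bigl\{\Bigl(\frac r{r_k}\Bigr)^4,\Bigl(\frac{r_k}r\Bigr)^e\Bigr\}\qquad\text{on }I_k.$$
Since $u_k=1$ on $[r_k,2r_k]$, the denominator of $Q_e(u_k)$ is at least $w(r_k)r_k/C(N)$. The numerator comes from the two transition intervals, and is at most
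$$C(N)\,w(r_k)\Bigl(\frac{t_k^3}{r_k^4}+\frac{r_k^e}{t_{k-1}^{e+1}}\Bigr).$$
Using $t_k=r_k^2$ and $r_k=t_{k-1}^4$, and enlarging $C(N)$, we obtain
$$Q_e(u_k)\le C(N)\bigl(r_k+t_{k-1}^{3e-5}\bigr)\le2C(N)\delta.\qedhere$$
\end{proof}

\section{Proof of Claim (A)}

We obtain $g_\epsilon$ from a Cheeger deformation in which the size of the group factor depends on $r$. The total space may have some negative curvature, so we estimate only its horizontal planes.

Call smooth functions $b,\rho$ on an interval $[r_-,r_+]$ \emph{admissible} if $\rho>0$, $b>0$ in the interior, and the following holds at each endpoint: $b$ extends smoothly as an odd function with $|b'|=1$, and $\rho$ extends smoothly as an even function. Write $x_+=\max\{x,0\}$.

\begin{proposition}\label{prop-curv}
Suppose that $b,\rho$ are admissible and that, in the interior of the interval,
\begin{equation}\label{eq-conditions}
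\begin{aligned}
-\frac{b''}b&>1+\frac{b^2}{\rho^2}\Bigl(1+\frac{\rho''}\rho\Bigr)_+,\\
\frac{1-(b')^2}{b^2}&>1+\frac{2b^2}{\rho^2}\Bigl(1+\frac{b'\rho'}{b\rho}\Bigr)_+,\\
\frac{1-(\rho')^2}{\rho^2}&>1.
\end{aligned}
\end{equation}
Then \eqref{eq-metric}, with $a^{-2}=b^{-2}+\rho^{-2}$, is a smooth metric on $S^8$ with $\sec\ge1$.
\end{proposition}

\begin{proof}
By admissibility, $dr^2+b^2g_0+\rho^2g_{S^3}$ is a smooth metric on $S^8\times S^3$, where $g_{S^3}$ is the unit round metric. The diagonal right action of $\Sp(1)$ is free and isometric, and the quotient is $S^8$. Horizontal vectors of the Hopf bundle, and $\partial_r$, keep their lengths in the quotient. The field $\xi_i$ acquires squared length $b^2-b^4/(b^2+\rho^2)=a^2$. So the quotient metric is \eqref{eq-metric}.

By O'Neill's formula and continuity, it suffices to bound below the curvature of planes orthogonal to the orbits, at points with $r_-<r<r_+$. Let $T$ and $S$ be the tangent spaces of the factors $S^7$ and $S^3$. The curvature operator of a doubly warped product is diagonal (see \cite[Chapter 4]{Pe16}). On the summands
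$$\partial_r\wedge T,\qquad\Lambda^2T,\qquad\partial_r\wedge S,\qquad T\wedge S,\qquad\Lambda^2S$$
its eigenvalues are, in this order,
$$k_1=-\frac{b''}b,\quad k_2=\frac{1-(b')^2}{b^2},\quad k_3=-\frac{\rho''}\rho,\quad k_4=-\frac{b'\rho'}{b\rho},\quad k_5=\frac{1-(\rho')^2}{\rho^2}.$$

Let $e_i$ be the unit Killing fields of the right action on the unit $S^3$. The orbit is spanned by the vectors $\xi_i+e_i$. So the vectors orthogonal to it are
$$x\,\partial_r+v+Lv\qquad(x\in\mathbb R,\ v\in T),\qquad Lv=-\frac{b^2}{\rho^2}\sum_i\sigma_i(v)\,e_i.$$
In the warped metric, $|Lv|\le(b/\rho)|v|$.

Take two orthonormal such vectors, given by $(x,v)$ and $(y,z)$. Let $\omega_1,\dots,\omega_5$ be the components of their wedge product in the five summands. Then
$$\omega_1=\partial_r\wedge(xz-yv),\qquad\omega_3=\partial_r\wedge L(xz-yv),$$
$$\omega_2=v\wedge z,\qquad\omega_4=v\wedge Lz-z\wedge Lv.$$
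Hence $|\omega_3|^2\le(b/\rho)^2|\omega_1|^2$. Neither $\omega_2$ nor $\omega_4$ changes when a multiple of $v$ is added to $z$. So in comparing them we may assume $v\perp z$, and then
$$|\omega_4|^2=|v|^2|Lz|^2+|z|^2|Lv|^2\le2(b/\rho)^2|\omega_2|^2.$$
Since $\sum|\omega_i|^2=1$, the curvature of the plane, minus $1$, equals
\begin{align*}
\sum_{i=1}^5(k_i-1)|\omega_i|^2\ge{}&\Bigl(k_1-1-\frac{b^2}{\rho^2}(1-k_3)_+\Bigr)|\omega_1|^2\\
&+\Bigl(k_2-1-\frac{2b^2}{\rho^2}(1-k_4)_+\Bigr)|\omega_2|^2+(k_5-1)|\omega_5|^2.
\end{align*}
This is nonnegative by \eqref{eq-conditions}.
\end{proof}

\begin{proof}[Proof of (A)]
Step 1. Put $b=\epsilon^2B$ and $\rho=\epsilon^3P$. We check that, for small $\epsilon$, the inequalities \eqref{eq-conditions} hold on all of $(0,1)$.

By \eqref{eq-concave}, the first inequality has left side at least $2$ and right side equal to $1$. For small $\epsilon$ we have $|b'|\le1/2$, so the left side of the second is at least $\epsilon^{-4}/(2\max B^2)$. Its right side is at most
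$$1+2\epsilon^{-2}\max_{[0,1]}\Bigl(\frac{B^2}{P^2}+\frac{B\,|B'P'|}{P^3}\Bigr).$$
The third inequality holds because $\rho$ and $\rho'$ are $O(\epsilon^3)$. Fix such an $\epsilon$.

Step 2. We round off the end $r=0$. Take $r_*>0$ small, so that $r_*<t_N$ and $0<b'(r_*)\le1/2$. Set
$$\mu=\frac{b(r_*)}{\sqrt{1-b'(r_*)^2}},\qquad h=\mu\arccos b'(r_*),\qquad r_-=r_*-h.$$
Then $\mu\le h\le2\mu$, and $\mu\to0$ as $r_*\to0$. To the left of $r_*$ we redefine the functions, on $[r_-,r_*]$, by
$$b(r)=\mu\sin\frac{r-r_-}\mu,\qquad\rho(r)=\rho(r_*)+\rho'(r_*)\,\frac{(r-r_-)^2-h^2}{2h}.$$
They match the old functions to first order at $r_*$, and they have the parity required at $r_-$.

On this cap the left sides of the first two inequalities in \eqref{eq-conditions} equal $\mu^{-2}$. As $r_*\to0$ with $\epsilon$ fixed, $\rho$ stays bounded away from zero there, and
$$b\le\mu,\qquad|b'|\le1,\qquad|\rho'|\le|\rho'(r_*)|,\qquad|\rho''|\le|\rho'(r_*)|/\mu.$$
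So both right sides are $1+O(\mu)$. The third inequality persists since $\rho$ and $\rho'$ remain $O(\epsilon^3)$. Thus \eqref{eq-conditions} holds on the cap when $r_*$ is small. Round off the end $r=1$ in the same way, with $r$ replaced by $1-r$.

Step 3. The functions are now $C^1$, and smooth except at two junction points outside $J$. The inequalities \eqref{eq-conditions} are strict at the junctions for both one-sided second derivatives. Only the first inequality involves second derivatives. For fixed $(b,b',\rho,\rho')$ it defines an open convex set of pairs $(b'',\rho'')$.

Mollify $b$ and $\rho$ with the same kernel near each junction. Join the result to the old functions by a cutoff that varies only where they are smooth. This changes $(b,b',\rho,\rho')$ arbitrarily little. The new pair $(b'',\rho'')$ is arbitrarily close to an average of its old values at nearby points. Hence \eqref{eq-conditions} is preserved.

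The resulting functions are admissible and are unchanged on $J$. Proposition \ref{prop-curv} gives $g_\epsilon$.
\end{proof}

\section{Appendix on other exponents}

The same construction shows that Theorem \ref{thm-poincare} has no analogue in $L^q$, for any finite $q\ge2$.

\begin{theorem}\label{thm-Lq}
Let $2\le q<\infty$, and let $m$ be an integer with $2m\ge q$. For all $N\ge1$ and $\eta>0$ there are a metric on $S^{4m+4}$ with $\sec\ge1$ and an $N$-dimensional space $E$ of exact $4$-forms such that
$$\|\omega\|_{L^q}\le\eta\,\|\alpha\|_{L^q}\qquad\text{whenever }\omega\in E\text{ and }d\alpha=\omega.$$
\end{theorem}

Every subspace of codimension less than $N$ in the closed $4$-forms contains a nonzero element of $E$. So no uniform Poincar\'e inequality holds on such a subspace.

\begin{proof}
Replace $S^7$ by the unit sphere $S^{4m+3}\subset\mathbb H^{m+1}$, and $G$ by $\Sp(m+1)\times\Sp(1)$. Section 5 does not use the dimension of the sphere, so it provides metrics $g_\epsilon$ with $\sec\ge1$. The construction of $\theta$ and the formulas \eqref{eq-norms} are unchanged, apart from the constants. The isotropy representation of $\Sp(m)\times\Sp(1)$ on $\operatorname{Im}\mathbb H\oplus\mathbb H^m$ again has no nonzero invariant vector or $2$-form. So all $G$-invariant $2$-forms on $S^{4m+4}$ vanish.

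Let $E$ consist of the forms $d(u\theta)$, with $u$ in the span of $u_1,\dots,u_N$. Suppose $d\alpha=d(u\theta)$, and let $\bar\alpha$ be the average of $\alpha$ over $G$. The form $\bar\alpha-u\theta$ is closed and invariant. As $H^3(S^{4m+4};\mathbb R)=0$, it is the differential of an invariant $2$-form, and so it vanishes. Therefore $\dim E=N$, and
$$\|\alpha\|_{L^q}\ge\|\bar\alpha\|_{L^q}=\|u\theta\|_{L^q}.$$

The supports of the $u_k$ are disjoint, so it remains to estimate each $u_k$ separately. The volume density is now $a^3b^{4m}$. As in Section 4,
$$\lim_{\epsilon\to0}\frac{\|d(u_k\theta)\|_{L^q}^q}{\|u_k\theta\|_{L^q}^q}=\frac{\int_J|u_k'|^q\,w\,dr}{\int_Ju_k^q\,w\,dr},\qquad w=B^{4m}P^{3-3q}.$$
By Lemma \ref{lem-profile}, this limit is at most $C(N,m,q)$ times
$$\frac{t_k^{1-q}}{r_k}\Bigl(\frac{t_k}{r_k}\Bigr)^{4m}+\frac{t_{k-1}^{1-q}}{r_k}\Bigl(\frac{r_k}{t_{k-1}}\Bigr)^{3q-3}=r_k^{4m+1-2q}+t_{k-1}^{8q-12}\le2\delta.$$
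Choose $\delta$ small, and then $\epsilon$ small.
\end{proof}

\end{document}
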